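# Gapped edges and the triviality of invertible phases in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study interfaces between invertible states of interacting two-dimensional lattice systems, bosonic or fermionic, with a finite on-site symmetry that may be trivial. We show that two periodic invertible states admit a symmetric gapped interface if and only if they are in the same phase. In particular, no non-trivial periodic invertible state has a symmetric gapped edge. The interface need not be periodic, frustration-free or of finite range. The proof uses no topological invariant, so it applies whatever the classification of invertible phases turns out to be.

## 1 Introduction

A non-trivial insulator without anyons is expected to reveal itself at its boundary: no symmetric choice of boundary interactions should produce a gapped, non-degenerate ground state. For free fermions this bulk-edge correspondence is a theorem of index theory [1]. For interacting systems, the known obstructions are tied to particular invariants. A non-zero Hall conductance is one such obstruction, because it is locally computable [2]. A non-trivial class in $H^3(G,U(1))$ obstructs a short-range entangled symmetric edge [3]. The chiral central charge is expected to play the same role when there is no symmetry [4].

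Arguments of this kind give the full correspondence only if the invariants are complete, and the classification of two-dimensional invertible phases is still conjectural [5]. It is therefore natural to seek a direct argument which starts from a gapped edge and disentangles the bulk.

Such arguments exist under stronger hypotheses. Kim and Ranard [6] map a state with a gappable boundary to a string-net, assuming that bulk and boundary satisfy the entanglement bootstrap axioms exactly. The recent extension [7] also requires exact axioms. Both works leave open the case of states with tails. Jones, Sopenko and Thorngren [5] classify invertible states of zero correlation length by a boundary algebra, using infinite-dimensional ancillas. It is also understood that an *invertible* interface gives a gapped path, by Kitaev's construction of creating interfaces in pairs and annihilating them with their neighbors [8]. What has been missing is a way to pass from a spectral gap at the edge to any such structure.

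We supply this step. The definitions are in Section 2.

**Theorem 1.** *Let $\psi_-$ and $\psi_+$ be periodic invertible states of a bosonic or fermionic system on $\mathbb Z^2$ with a finite on-site symmetry $G$. There is a $G$-invariant gapped interface between them if and only if they are in the same phase. Every such interface is itself invertible. In particular, a periodic invertible state has a $G$-invariant gapped edge if and only if it is trivial.*

Here "same phase" has its strong meaning. After adding ancillas of bounded dimension, the states are related exactly by a symmetric finite-time evolution with almost local interactions. Non-trivial invertible states are known to exist, both with and without symmetry [9].

The proof has three parts. First, we show that a gapped line defect in a product state can be disentangled, after taking finitely many copies. This rests on a clustering estimate obtained from Hamiltonian terms that do not excite the ground state, together with the Fawzi–Renner recovery map [10]. Second, we use an edge to create wide strips of the bulk state, and we join the strips along their edges. Third, we fold the plane to show that the mirror image of a periodic invertible state is its inverse. Sopenko [11] proved the last statement for a coarser equivalence relation.

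The paper is organized as follows. Section 2 contains definitions and basic estimates. Section 3 treats line defects, and Section 4 proves Theorem 1. Appendix A proves a criterion for triviality, and Appendix B contains a lemma on von Neumann algebras.

## 2 Preliminaries

### 2.1 Basic definitions

Fix a finite group $G$ and a central element $z$ with $z^2=1$, the fermion parity. Bosonic systems have $z=1$. A *system* assigns to every site $p=(x,y)\in\mathbb Z^2$ the same finite-dimensional unitary representation $V$ of $G$, graded by $z$, with a distinguished invariant unit vector $|0\rangle$. Its algebra $\mathscr A$ is the graded tensor product of the algebras $\mathrm{End}\,V$. Stacking two systems gives a system with two *layers*.

All states are $G$-invariant unless they are auxiliary objects in a proof. The *vacuum* $\mathbf 0$ is the product of the states $|0\rangle$, and $n_p=1-|0\rangle\langle0|_p$. We write $\varphi_X$ for the restriction of a state to $X$, and $\varphi\alpha$ for $\varphi\circ\alpha$. A state is *periodic* if it is invariant under $L\mathbb Z^2$ for some $L\ge1$.

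For fermions, an ordering of disjoint regions identifies their graded tensor product with an ordinary one (the Jordan–Wigner transformation). Even observables in a region then act on the corresponding factor. Hence entropies of even states obey the usual inequalities.

We use the maximum metric. The ball of radius $r$ about $p$ is $B_r(p)$, and $X^{+r}$ is the $r$-neighborhood of $X$. A *rapid* function is a positive non-increasing function of order $O(r^{-\infty})$. The letters $f,g$ denote rapid functions, which may change from line to line.

Let $\mathbb E_Y:\mathscr A\to\mathscr A_Y$ be the partial expectation in the vacuum outside $Y$. A family $(a_p)$ is *$f$-local* if $\|a_p\|\le f(0)$ and $\|a_p-\mathbb E_{B_r(p)}a_p\|\le f(r)$. It is *almost local* if this holds for some $f$. An *interaction* is an almost local family of even self-adjoint observables.

Following [2], a *locally generated automorphism* (LGA) is the time-one evolution under a piecewise continuous, uniformly almost local, $G$-invariant interaction $k_p(t)$. LGAs form a group, which contains the finite-depth circuits with invariant gates.

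We use three standard consequences of the Lieb–Robinson bound [2, 12]. Let $\alpha,\alpha'$ be evolutions for time at most one with $f$-local generators $k,k'$. Let $\gamma$ be a product of $n$ such evolutions. For $a\in\mathscr A_X$,

$$\mathrm{dist}\big(\alpha^{\pm1}(a),\mathscr A_{X^{+r}}\big)\le |X|\,g(r)\,\|a\|,\tag{1}$$

$$\mathrm{dist}\big(\gamma^{\pm1}(a),\mathscr A_{X^{+r}}\big)\le n|X|(2r+1)^2g(r/n)\,\|a\|,\tag{2}$$

$$\|\alpha(a)-\alpha'(a)\|\le\|a\|\sum_p\min\Big\{2\sup_t\|k_p(t)-k'_p(t)\|,\ g(\mathrm{dist}(p,X))\Big\}.\tag{3}$$

The function $g$ depends only on $f$, and not on $\dim V$. The bound (2) follows by iterating (1), and (3) is Duhamel's formula.

Let $\tau_t$ be the dynamics of an interaction. By (2), the tails of $\tau_t(a_p)$ are $O(r^{-k})$ for every $k$, with constants polynomial in $t$. So integrating $\tau_t(a_p)$ against a rapidly decaying function of $t$ preserves almost locality.

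The *truncation* of an LGA to $Y$ is generated by $\mathbb E_Yk_p(t)$, $p\in Y$. We write $\alpha_<$ and $\alpha_>$ for the truncations to $x\le0$ and $x>0$.

We also use the gentle measurement bound

$$\|\varphi-\varphi_{Z^c}\otimes\mathbf 0_Z\|\le4\Big(\sum_{p\in Z}\varphi(n_p)\Big)^{1/2}.\tag{4}$$

### 2.2 Gapped states

A state $\varphi$ is *gapped* if there are an interaction $h$ and $\Delta>0$ such that, for all local $a$,

$$\sum_p\varphi(a^*[h_p,a])\ge\Delta\big(\varphi(a^*a)-|\varphi(a)|^2\big).\tag{5}$$

Equivalently, the GNS Hamiltonian satisfies $H\Omega=0$ and $H\ge\Delta(1-P)$, where $P=|\Omega\rangle\langle\Omega|$. Gapped states are pure. The property is preserved by stacking and by LGAs.

Choose a real even Schwartz function $\nu$ with $\int\nu=1$ and Fourier transform supported in $(-\Delta,\Delta)$. As in [4, Appendix D] and [2], put

$$\tilde h_p=\int\nu(t)\,\tau_t(h_p)\,dt-\varphi(h_p).$$

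This interaction generates the same dynamics as $h$, and $\tilde h_p\Omega=0$. Therefore $Ha\Omega=\sum_p\tilde h_pa\Omega$ for local $a$.

A *column* is an operator $\mathcal H\to\mathcal H\otimes\mathbb C^n$. Operators on $\mathcal H$ act trivially on $\mathbb C^n$.

**Lemma 2.1.** *Let $u$ and $v$ be columns of norm at most one. Suppose that the entries of $u$ are local, and that $\|\tilde h_pu\Omega\|\le g(\mathrm{dist}(p,T))$ for a finite set $T$. Suppose that the entries of $v$ commute with all even observables outside a set $S$. Then*

$$|\langle v\Omega,(1-P)u\Omega\rangle|\le\sum_{q\in T}f(\mathrm{dist}(q,S)),$$

*where $f$ depends only on $h$, $\Delta$ and $g$.*

The hypothesis on $u$ holds, with $g$ determined by $\tilde h$, whenever $u$ is supported in $T$.

**Proof.** Since $P=\int\nu(t)e^{itH}dt$,

$$(1-P)u\Omega=-i\sum_p\int dt\,\nu(t)\int_0^t ds\;e^{isH}\tilde h_pu\Omega.$$

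The number $|\langle v\Omega,e^{isH}\tilde h_pu\Omega\rangle|$ is at most $g(\mathrm{dist}(p,T))$. It is also at most

$$\|\tau_s(\tilde h_p)v\Omega\|=\|[\tau_s(\tilde h_p),v]\Omega\|.$$

After integration, the term $p$ is thus bounded by a rapid function of $\max\{\mathrm{dist}(p,T),\mathrm{dist}(p,S)\}$. If $q\in T$ is nearest to $p$, this maximum is at least $\max\{|p-q|,\mathrm{dist}(q,S)/2\}$. Now sum over $p$. ∎

### 2.3 Invertible phases and interfaces

We compare states on a common system, filling unused layers with the vacuum. Two states are *in the same phase*, $\varphi\simeq\varphi'$, if they are related by an LGA after vacuum layers are added. A state is *trivial* if $\varphi\simeq\mathbf 0$. A state $\psi$ is *invertible* if $(\psi\otimes\bar\psi)\alpha=\mathbf 0$ for some state $\bar\psi$ and some LGA $\alpha$. Invertible states are gapped, since (5) holds with $h_p=(\mathrm{id}\otimes\bar\psi)(\alpha(n_p))$ and $\Delta=1$.

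An LGA is *localized on the line* $x=0$ if $\|k_p(t)\|\le f(|x|)$. These LGAs form a normal subgroup, because conjugating the evolution conjugates each term of its generator. We write $\varphi\sim\varphi'$ if the states are related by such an LGA after vacuum layers are added. This relation is preserved by stacking, by horizontal translation, and by applying the same LGA to both sides.

A state $\omega$ is an *interface* between $\psi_-$ and $\psi_+$, written $\omega\in(\psi_-|\psi_+)$, if for every almost local family $(a_p)$ there is a rapid $f$ with

$$|\omega(a_p)-\psi_\pm(a_p)|\le f(|x|)\qquad\text{for }\pm x>0.$$

Interfaces can be stacked and transformed by LGAs. By (3), $\omega\alpha_<\in(\psi_-\alpha\,|\,\psi_+)$. An *edge* of $\psi$ is an element of $(\psi|\mathbf 0)$. A *line defect* is a gapped element of $(\mathbf 0|\mathbf 0)$.

**Lemma 2.2.** *Let $\omega\in(\psi_-|\psi_+)$ with $\psi_\pm$ invertible. If $a\in\mathscr A_X$ and $X\subset\{\pm x\ge r\}$, then $|\omega(a)-\psi_\pm(a)|\le|X|f(r)\|a\|$.*

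**Proof.** Let $(\psi_\pm\otimes\bar\psi)\alpha=\mathbf 0$. In the state $(\omega\otimes\bar\psi)\alpha$, the expectation of $n_p$ decays rapidly as $\pm x\to\infty$. Approximate $\alpha^{-1}(a)$ on $X^{+r/2}$ using (1), and apply (4). ∎

The following criterion turns approximate disentangling into exact disentangling. Call $\varphi$ *$f$-testable above $R$* if, for every $p$ and every $\rho\ge R$, there is $Q\in\mathscr A_{B_{20\rho}(p)}$ with $0\le Q\le1$ and

$$\|(1-Q)\Omega\|\le f(\rho),\qquad\|bQ\|\le\|b\Omega\|+f(\rho)\|b\|\quad\text{for all }b\in\mathscr A_{B_\rho(p)}.\tag{6}$$

**Lemma 2.3.** *For every rapid $f$ there is $\varepsilon>0$ with the following property. If $R\ge1$ is an integer, $\varphi$ is $f$-testable above $R$, and $\varphi(n_p)\le\varepsilon R^{-2}$ for all $p$, then $\varphi\simeq\mathbf 0$. If in addition $\varphi(n_p)=O(|x|^{-\infty})$ uniformly in $y$, then $\varphi\sim\mathbf 0$.*

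The proof is in Appendix A.

## 3 Line defects

Put $m=4|G|$. The goal of this section is the following theorem.

**Theorem 2.** *If $\Phi$ is a stack of $m$ horizontal translates of a line defect, then $\Phi\sim\mathbf 0$.*

Some power is necessary, as the Kitaev chain shows. For chains, related results are the area law [13], the split property [14], and the triviality of invertible states [15]. We need a separate argument, because our defects have infinite width, their interactions have only superpolynomial decay, and they are not assumed invertible.

### 3.1 Bounded entanglement

Let $\varphi$ be a line defect, and put $d=\dim V$. Since $\varphi(n_p)\le f(|x|)$, the entropy of a site is at most $e(|x|)$ for some rapid $e$. For a finite set of rows $J$, put $J_M=[-M,M]\times J$. The limit $S(J)=\lim_{M\to\infty}S(J_M)$ exists and is $O(|J|)$. We use these limits to define the mutual information $\mathcal I$ for sets of rows.

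**Lemma 3.1.** *For every $\delta>0$ there are $\theta>0$ and an integer $r$ with the following property. For every multiple $k$ of $r$ there is an integer $D$ such that, whenever $C^-,I,C^+$ are consecutive intervals of rows with $|C^\pm|=k$ and*

$$\mathcal I(C^-:IC^+)\le\theta k,\qquad\mathcal I(C^+:IC^-)\le\theta k,\tag{7}$$

*there is an interval $J$ with $I\subset J\subset C^-IC^+$ for which the $D$ largest eigenvalues of $\rho_{J_M}$ have sum at least $1-\delta$, for all large $M$.*

The idea is to erase the interior of $J_M$ and rebuild it from its ends. The rebuilt state has little entanglement, and the gap forces it to be close to $\varphi$. Rebuilding states with recovery maps is a technique used in [16].

**Proof.** Divide $C^\pm$ into blocks of $r$ rows. Expand (7) by the chain rule, starting next to $I$. This gives blocks $A^\pm\subset C^\pm$ with $\mathcal I(A^\pm:IC^\mp|B^\pm)\le\theta r$, where $B^\pm$ consists of the rows between $A^\pm$ and $I$. Put $A=A^-A^+$, $B=B^-B^+$ and $J=IB$. Then

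$$\mathcal I(A:I|B)\le\mathcal I(A^-:IB^+|B^-)+\mathcal I(A^+:IB^-A^-|B^+)\le2\theta r.$$

So $\mathcal I(A_M:I_M|B_M)\le3\theta r$ for large $M$.

Put $X=J_M$ and define

$$Y=\{(x,y):|x|\le2M,\ \mathrm{dist}(y,J)\le\max(r,|x|)\},\qquad Z=Y\setminus(X\cup A_M).$$

Factor the GNS space in the order $I_M,B_M,A_M,Z,Y^c$.

The Fawzi–Renner theorem [10] says that if $\mathcal I(A:I|B)\le\epsilon$, then some channel $\mathcal R:B\to IB$ satisfies $\|\rho_{IBA}-\mathcal R(\rho_{BA})\|_1\le2\sqrt\epsilon$. Apply it to $A_M,I_M,B_M$, and set

$$\sigma=\mathcal R\big(\mathrm{tr}_{I_M}|\Omega\rangle\langle\Omega|\big).$$

This state has a purification $u\Omega$, where $u$ is an isometric column supported in $X$.

The states $\sigma$ and $\varphi$ agree on $Z$, and

$$\sum_{p\in Z}\varphi(n_p)\le O(r^{-\infty})+o(1)\qquad(M\to\infty).$$

By (4), $\|\sigma_Y-\varphi_Y\|\le2\sqrt{3\theta r}+O(r^{-\infty})+o(1)$. Uhlmann's theorem gives an isometric column $v$, acting on the factor $Y^c$, with

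$$\|u\Omega-v\Omega\|\le\|\sigma_Y-\varphi_Y\|^{1/2}.$$

Let $q=(x,y)\in X$, and let $t$ be the distance from $y$ to the nearer endpoint of $J$. Then

$$\mathrm{dist}(q,Y^c)\ge\min\{M,\ (t+\max(r,|x|))/2\}.$$

Lemma 2.1 therefore gives $|\langle v\Omega,(1-P)u\Omega\rangle|\le O(r^{-\infty})+o(1)$, where the first term is independent of $J$. Choose $r$ large, then $\theta$ small, then $M$ large. We obtain

$$1-\langle\Omega|\sigma|\Omega\rangle=\langle u\Omega,(1-P)u\Omega\rangle\le\delta/2.$$

Finally, let $\Pi$ project the sites of $B_M$ with $|x|>l$ onto the vacuum. Since $|B|\le2k$, we can choose $l$, depending only on $k$ and $\delta$, so that $\|\Pi\Omega-\Omega\|\le\delta/4$. On $B_M$ the projection $\Pi$ has rank at most $D=d^{2k(2l+1)}$.

Replace $\Omega$ by $\Pi\Omega$ in the definition of $\sigma$. The result $\sigma'$ has trace at most one and satisfies $\langle\Omega|\sigma'|\Omega\rangle\ge1-\delta$. It is a mixture of vectors of Schmidt rank at most $D$ between $X$ and $X^c$. One of these vectors, once normalized, has squared overlap at least $1-\delta$ with $\Omega$. This proves the claim. ∎

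**Lemma 3.2.** *There are $k$ and $c>0$ such that every interval $I$ lies in an interval $J\subset I^{+k}$ with $\mathrm{tr}\,\rho_{J_M}^2\ge c$ for all large $M$.*

**Proof.** Let $s(n)$ be the supremum of $S(J)$ over intervals of length $n$. It is subadditive, so $s=\lim s(n)/n=\inf s(n)/n$ exists. We first show that $s=0$.

Fix $\delta>0$, and take $\theta,r$ from Lemma 3.1. Put $\theta'=\min(\delta,\theta/8)$. Choose a multiple $k$ of $r$ with $s(k)\le(s+\theta')k$. For $N=4qk$, choose an interval $W$ of length $N$ with $S(W)\ge(s-\theta')N$. Divide $W$ into cells $C_1,\dots,C_{4q}$ of length $k$. Then

$$\sum_i\mathcal I(C_i:C_{>i})=\sum_i\mathcal I(C_i:C_{<i})=\sum_iS(C_i)-S(W)\le\theta qk.$$

So there are a cell $C^-$ in the first quarter and a cell $C^+$ in the last quarter that satisfy (7), with $I$ the interval between them.

Let $J$ be given by Lemma 3.1. Write $\rho_{J_M}=(1-\delta_0)\rho'+\delta_0\rho''$, where $\delta_0\le\delta$, the rank of $\rho'$ is at most $D$, and both states are even. By concavity of the entropy, $\delta_0S(\rho''_p)\le\min\{\delta\log d,e(|x|)\}$ at each site. Hence

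$$S(J)\le\log(2D)+\kappa(\delta)|J|,\qquad\kappa(\delta)=\sum_x\min\{\delta\log d,e(|x|)\}.$$

At most $2q$ cells lie outside $I$, and $S(I)\le S(J)+O(k)$. Therefore

$$(s-\theta')N\le\log(2D)+O(k)+\kappa(\delta)N+(s+\theta')N/2.$$

Letting $q\to\infty$ gives $s\le2\kappa(\delta)+3\delta$. Letting $\delta\to0$ gives $s=0$.

Now take $\delta=1/2$, and choose a multiple $k$ of $r$ with $2s(k)\le\theta k$. Then (7) holds for *every* interval $I$. Lemma 3.1 gives the result with $c=1/(4D)$. ∎

### 3.2 Cutting a line defect

**Lemma 3.3.** *Let $B=B_r((0,y_0))$. Let $\Lambda_+$ and $\Lambda_-$ be the parts of $B^c$ with $y>y_0$ and $y\le y_0$. Then, uniformly in $y_0$,*

$$\|\varphi_{B^c}-\varphi_{\Lambda_+}\otimes\varphi_{\Lambda_-}\|\le f(r).$$

**Proof.** We may take $y_0=0$ and $r\ge2k$. Define the cones $K_\pm=\{\pm y\ge\max(|x|,r+1)\}$. Fix an even local observable $a$ in $K_+\cup K_-$ with $\|a\|\le1$. Apply Lemma 3.2 to $I=[1,n]$, and put $X=J_M$. Take $n$ and $M$ so large that $X$ contains the part of $\mathrm{supp}\,a$ in $K_+$.

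Consider two copies of the system, with ground state $\hat\Omega=\Omega\otimes\Omega$, and let $a$ act on the first copy. Let $F$ exchange the two copies on $X$. For fermions, take the graded exchange composed with the parity of one copy on $X$. In both cases $F$ is an even unitary, and

$$\langle F\rangle=\mathrm{tr}\,\rho_X^2\ge c,\qquad\langle F^*aF\rangle=(\varphi_{K_+}\otimes\varphi_{K_-})(a).$$

Moreover, $F$ commutes with $b\otimes1+1\otimes b$ whenever $b$ is even and supported in $X$ or in $X^c$. So $F$ and $F^*$ satisfy the hypothesis on $u$ in Lemma 2.1, with $T$ the set of boundary sites of $X$.

Put $a'=F^*aF$, so that $aF=Fa'$. Two applications of Lemma 2.1 give

$$|\langle aF\rangle-\langle a\rangle\langle F\rangle|+|\langle Fa'\rangle-\langle F\rangle\langle a'\rangle|\le2\sum_{q\in T}f(\mathrm{dist}(q,\mathrm{supp}\,a)).$$

Let $M\to\infty$ and then $n\to\infty$. The lateral sides and the top of $X$ drop out of the sum. A point $(x,y)$ on the bottom side is at distance at least $(\max(|x|,r)-k)/2$ from the cones. Thus $|\langle a\rangle-\langle a'\rangle|=O(r^{-\infty})$, uniformly in $a$.

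The rest of $B^c$ lies in $\{|x|>\max(r,|y|)\}$. The sum of $\varphi(n_p)$ over this set is $O(r^{-\infty})$. By (4), $\varphi_{B^c}$ is within $O(r^{-\infty})$ of a product state on $\Lambda_+$ and $\Lambda_-$. It is therefore also within $O(r^{-\infty})$ of the product of its own marginals. ∎

Now let $\Phi$ be as in Theorem 2, and let $\Omega$ be its GNS vector. Appendix B deduces from Lemma 3.3 that the GNS space factors as

$$\mathcal H=\mathcal H_{\le0}\otimes\mathcal H_{>0},\tag{8}$$

with a *linear* representation of $G$ on each factor. Their tensor product is the representation that fixes $\Omega$. This is the only place where we need $m$ copies.

A horizontal slab of finite height has $\sum_p\Phi(n_p)<\infty$, so it is represented on its Fock space over the vacuum. The group $G$ acts linearly on this Fock space and fixes the vacuum. Moving such slabs from one factor of (8) to the other defines $\mathcal H_{\le y}$ and $\mathcal H_{>y}$, with compatible linear representations, for every $y$.

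Let $V$ now be the on-site space of $\Phi$. Add vacuum layers to enlarge it to $V^{\otimes3}\otimes\mathbb C[G]$.

**Lemma 3.4.** *For every $y_0$ and every large $r$, there are an invariant unitary $u$ supported in $B=B_r((0,y_0))$ and invariant unit vectors $\lambda\in\mathcal H_{\le y_0}$, $\mu\in\mathcal H_{>y_0}$ with $\|u\Omega-\lambda\otimes\mu\|\le f(r)$, uniformly in $y_0$.*

**Proof.** The density matrix $\rho_{B^c}$ has rank at most $N=(\dim V)^{|B|}$. Apply Lemma 3.3 to the line defect $\Phi$. It follows that each $\rho_{\Lambda_\pm}$ has weight $1-O(r^{-\infty})$ on its top $N$ eigenvectors.

Restrict $\rho_{\Lambda_\pm}$ to the $G$-span of these eigenvectors, which has dimension at most $N|G|$, and normalize. The canonical purification of this density matrix is an invariant vector.

Each half of $B$ contains at least a third of the sites of $B$. After the enlargement, its Hilbert space therefore contains every representation of dimension at most $N|G|$. So the two purifications can be realized as invariant vectors $\lambda$ and $\mu$.

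The vectors $\Omega$ and $\lambda\otimes\mu$ have $O(r^{-\infty})$-close marginals on $B^c$. Uhlmann's theorem now gives $u$. It can be chosen invariant, because it comes from the polar decomposition of the invariant operator $\mathrm{tr}_{B^c}|\Omega\rangle\langle\lambda\otimes\mu|$. ∎

### 3.3 Disentangling a line defect

**Proof of Theorem 2.** Apply Lemma 3.4 at heights $y_1$ and $y_2=y_1+6r$, obtaining commuting unitaries $u_1$ and $u_2$. Put $X=[-3r,3r]\times(y_1,y_2]$.

Up to $O(r^{-\infty})$, the vector $u_1u_2\Omega$ is fixed by three commuting projections:

- the projection onto $\lambda_1\in\mathcal H_{\le y_1}$;
- the projection onto $\mu_2\in\mathcal H_{>y_2}$;
- the vacuum projection on the part of the slab outside $X$.

All three commute with $G$. Applying them and normalizing, we find an invariant unit vector $\chi\in\mathcal H_X$ with

$$\|u_1u_2\Omega-\lambda_1\otimes\chi\otimes|0\rangle\otimes\mu_2\|=O(r^{-\infty}).\tag{9}$$

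This shows that $\Phi$ is testable. Consider a ball $B_r(p)$.

- If $|x|\ge2r$, let $Q$ be the vacuum projection on the ball.
- If $|x|<2r$, take $y_1=y-3r$ and $Q=(u_1u_2)^*|\chi\rangle\langle\chi|u_1u_2$. The ball lies in $X$ and misses the supports of $u_1$ and $u_2$.

In both cases $Q$ is a projection supported in $B_{5r}(p)$, and $\|(1-Q)\Omega\|=O(r^{-\infty})$. For $b$ in the ball, $Qb^*bQ$ is a multiple of $Q$, so $\|bQ\|\,\|Q\Omega\|=\|bQ\Omega\|$. This gives (6) for all large radii.

Next, fix a large $r$ and apply the unitaries of Lemma 3.4 at all heights in $6r\mathbb Z$. In each rectangle $X$, apply an invariant unitary that takes $\chi$ to the vacuum. This is a circuit of range at most $8r$, supported in $|x|\le3r$. Call the resulting state $\Phi'$, so that $\Phi'\sim\Phi$.

By (9), $\sup_p\Phi'(n_p)=O(r^{-\infty})$. Conjugating the operators $Q$ for radius $2\rho$ by the circuit shows that $\Phi'$ is $f$-testable above $8r$, with $f$ independent of $r$. For large $r$, Lemma 2.3 gives $\Phi'\sim\mathbf 0$. ∎

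**Remark 3.1.** Up to $\sim$, a line defect $E$ can be moved to an unused layer. Indeed, Theorem 2 gives

$$E\otimes\mathbf 0\otimes\mathbf 0\sim E\otimes E^{\otimes(m-1)}\otimes E\sim\mathbf 0\otimes\mathbf 0\otimes E.$$

So we need not track which layers carry line defects.

## 4 Edges of invertible states

### 4.1 Comparing two interfaces

**Lemma 4.1.** *Let $\omega,\omega'\in(\psi_-|\psi_+)$, with $\omega$ invertible and $\omega'$ gapped. Then $\omega'\otimes E\sim\omega$ for some line defect $E$.*

**Proof.** Let $(\omega\otimes\bar\omega)\alpha=\mathbf 0$. Then $D=(\omega'\otimes\bar\omega)\alpha$ is a line defect. Put $E=D^{\otimes(m-1)}$. Theorem 2 gives $D\otimes E\sim\mathbf 0$. Applying $\alpha^{-1}$ to both sides, we get

$$\omega'\otimes\bar\omega\otimes E\sim\omega\otimes\bar\omega.$$

Stack both sides with a new copy of $\omega$. Then apply $\alpha$ to that copy and $\bar\omega$, which turns this pair into the vacuum on both sides. ∎

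### 4.2 Building the bulk from strips

**Lemma 4.2.** *Let $(\psi\otimes\bar\psi)\alpha=\mathbf 0$, and let $\psi$ be invariant under a non-zero horizontal translation. If both $\psi$ and $\bar\psi$ have gapped edges, then $\psi$ is trivial.*

**Proof.** Let $L$ be a horizontal period of $\psi$. Let $\omega\in(\psi|\mathbf 0)$ and $\eta\in(\bar\psi|\mathbf 0)$ be gapped. A subscript $n$ on a state or an LGA denotes translation by $n$ to the right.

*Step 1: moving the edge.* The state $D=(\omega\otimes\eta)\alpha_<$ is a line defect. Replace $\eta$ by $\eta\otimes D^{\otimes(m-1)}$. By Theorem 2, we may then assume

$$(\omega\otimes\eta)\alpha_<\sim\mathbf 0.$$

In particular, $\omega$ is invertible. Lemma 4.1 gives $\omega_L\otimes E'\sim\omega$ for some line defect $E'$. Composing $m$ translates of this relation gives

$$\omega_{mL}\otimes E'\otimes E'_L\otimes\dots\otimes E'_{(m-1)L}\sim\omega.$$

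By Theorem 2, $\omega_{mL}\sim\omega$. The same argument applies to every invertible edge of $\psi$.

*Step 2: joining two edges.* The state $\omega'=(\psi\otimes\eta)\alpha_<$ is a gapped element of $(\mathbf 0|\psi)$. Regard $\psi$, $\omega$ and $\omega'$ as states of one system $\mathscr B$.

On two copies of $\mathscr B$, let $\psi^\times$ be $\psi\otimes\mathbf 0$ with the copies exchanged at all sites with $x>0$. It is invertible. Both $\psi^\times$ and $\omega\otimes\omega'$ lie in $(\psi\otimes\mathbf 0\,|\,\mathbf 0\otimes\psi)$. By Lemma 4.1, $\omega\otimes\omega'\otimes E\sim\psi^\times$ for some line defect $E$.

To absorb $E$, we use $m$ types of edge. For $0\le j<m$, define

$$\omega^j=\omega\otimes E^{\otimes j},\qquad\eta^j=\eta\otimes E^{\otimes(m-j)},\qquad\omega'^{\,j}=(\psi\otimes\eta^j)\alpha_<.$$

Read the index $j$ modulo $m$. Enlarge the systems once by enough vacuum layers. By Theorem 2, Remark 3.1 and Step 1, there are LGAs $\beta^j,\vartheta^j,\zeta^j$, localized on the line, such that

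$$(\omega^j\otimes\eta^j)\alpha_<=\mathbf 0\beta^j,\qquad\omega^j\vartheta^j=\omega^j_{mL},\qquad(\omega^j\otimes\omega'^{\,j-1})\zeta^j=\psi^\times.\tag{10}$$

These finitely many objects are fixed from now on.

*Step 3: strips.* Let $w$ be a large multiple of $mL$. Write $\varphi\approx\varphi'$ on $Y$ if

$$|\varphi(a)-\varphi'(a)|\le|X|\,\|a\|\,O(w^{-\infty})$$

for all finite $X\subset Y$ and $a\in\mathscr A_X$. By (1), this relation survives a fixed LGA if $Y$ is shrunk by a small multiple of $w$.

Define the strip of type $j$ by $S^j=(\omega^j_w\otimes\eta^j)\alpha_<$. Lemma 2.2 and (3) give

$$S^j\approx\omega'^{\,j}\ \text{ on }x\le\tfrac34w,\qquad S^j\approx\omega^j_w\ \text{ on }x\ge\tfrac14w.\tag{11}$$

By (10),

$$S^j=\mathbf 0\,\beta^j\prod_{n=0,\,mL,\,\dots,\,w-mL}\big(\alpha_<^{-1}\vartheta^j_n\alpha_<\big).$$

This product has $O(w)$ factors. Their generators are uniformly almost local, and each is localized, uniformly, on a vertical line in $0\le x\le w$.

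Truncate every factor to $-w/4\le x\le5w/4$. This changes each term of each generator by $O(w^{-\infty})$ in norm. Compare the two products one factor at a time. By (2), the evolved observable is supported in $X^{+w^2}$ up to $|X|\,\|a\|\,O(w^{-\infty})$. By (3), each replacement then costs $|X|\,\|a\|\,O(w^{-\infty})$. So the truncated strip also satisfies (11).

*Step 4: assembling the strips.* Start with the vacuum on two copies of $\mathscr B$. For each $i\in\mathbb Z$, create a truncated strip of type $-i$, translated by $iw$, on the copy $i\bmod2$. Strips on the same copy have disjoint supports, so they can be created in parallel.

Consider the window $W_i=\{|x-iw|\le0.7w\}$. It meets only the strips $i-1$ and $i$. By (11), the state on $W_i$ is $\approx$ the translate of $\omega^{1-i}\otimes\omega'^{\,-i}$, with the copies ordered according to the parity of $i$.

For every $i$, apply the corresponding translate of $\zeta^{1-i}$, truncated to $|x-iw|\le w/4$. By (10) and (3), the state on $W_i$ becomes $\approx$ the translate of $\psi^\times$.

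Finally, exchange the two copies on $iw<x\le(i+1)w$ for all odd $i$. The resulting state $\Phi$ satisfies

$$\Phi\approx\psi\otimes\mathbf 0\quad\text{on every }W_i.$$

It is obtained from the vacuum by $O(w)$ LGAs with uniformly almost local generators. In particular, $\Phi$ is trivial.

*Step 5: removing the error.* Put $\Xi=(\Phi\otimes\bar\psi)\alpha$, where $\alpha$ acts on $\bar\psi$ and on the layer that approximates $\psi$. Then $\Xi\simeq\bar\psi$. Every ball of radius $w/10$ lies in some window, so (1) gives

$$\sup_p\Xi(n_p)=O(w^{-\infty}).$$

We check that $\Xi$ is testable. We have $\Xi\otimes\psi=\mathbf 0\gamma$, where $\gamma$ is a product of $O(w)$ LGAs with uniformly almost local generators. For $\rho\ge w^2$, let $\Pi$ be the vacuum projection on $B_{2\rho}(p)$ in all layers. Set

$$Q=\mathbb E_{B_{3\rho}(p)}(\mathrm{id}\otimes\psi)\big(\gamma^{-1}(\Pi)\big).$$

The number of factors of $\gamma$ is $O(\sqrt\rho)$. So the errors in (2) are bounded by a rapid function of $\rho$ that does not depend on $w$.

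Since $(\Xi\otimes\psi)(\gamma^{-1}(\Pi))=1$, we get $\|(1-Q)\Omega\|^2\le\Xi(1-Q)=O(\rho^{-\infty})$. For $b\in\mathscr A_{B_\rho(p)}$, the observable $\gamma(b)$ is supported in $B_{2\rho}(p)$ up to a rapid error. Hence

$$\|bQ\|\le\|\gamma(b)\Pi\|\le\mathbf 0\big(\gamma(b^*b)\big)^{1/2}+f(\rho)\|b\|=\|b\Omega\|+f(\rho)\|b\|.$$

Thus $\Xi$ is $f$-testable above $w^2$, with $f$ independent of $w$. For large $w$, Lemma 2.3 shows that $\Xi$ is trivial. Therefore $\bar\psi$ is trivial, and $\psi\simeq\psi\otimes\bar\psi\simeq\mathbf 0$. ∎

### 4.3 Folding

Let $\psi^\varrho$ denote the image of $\psi$ under the reflection $\varrho(x,y)=(x,1-y)$.

**Lemma 4.3.** *If $\psi$ is periodic and invertible, then $\psi\otimes\psi^\varrho$ is trivial.*

**Proof.** Fold $\psi$ into a two-layer state $\psi^{\rm f}$. At a point $p$ with $y\ge1$, the first layer carries the original site $p$ and the second carries $\varrho(p)$. For $y\le0$, both layers are in the vacuum.

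Let $(\psi\otimes\bar\psi)\alpha=\mathbf 0$. Folding does not increase distances, so $\alpha$ folds to an LGA $\alpha^{\rm f}$ with $(\psi^{\rm f}\otimes\bar\psi^{\rm f})\alpha^{\rm f}=\mathbf 0$. Hence $\psi^{\rm f}$ and $\bar\psi^{\rm f}$ are invertible, and therefore gapped.

As $y\to+\infty$, the generator of $\alpha^{\rm f}$ differs from that of $\alpha\otimes\alpha^\varrho$ by $O(y^{-\infty})$. By (3), $\psi^{\rm f}$ is an edge of $\psi\otimes\psi^\varrho$ along a horizontal line. Likewise, $\bar\psi^{\rm f}$ is an edge of its inverse $\bar\psi\otimes\bar\psi^\varrho$, on the same side. Apply Lemma 4.2 with the lattice rotated by a right angle. ∎

**Proof of Theorem 1.** Suppose first that $\psi_+=\psi_-\beta$ after vacuum layers are added. Then $\psi_-\beta_>$ is an invertible, and hence gapped, interface.

Conversely, let $\omega\in(\psi_-|\psi_+)$ be gapped. By Lemma 4.3, after adding vacuum layers there is an LGA $\alpha$ with $(\psi_+\otimes\psi_+^\varrho)\alpha=\mathbf 0$. Then $(\omega\otimes\psi_+^\varrho)\alpha_>$ is a gapped edge of the periodic invertible state

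$$\psi=\psi_-\otimes\psi_+^\varrho.$$

The reflection $\varrho$ preserves each side of the line $x=0$. So the mirror image of this edge is a gapped edge of $\psi^\varrho$. By Lemma 4.3, $\psi^\varrho$ is an inverse of $\psi$. Lemma 4.2 now shows that $\psi$ is trivial, and

$$\psi_-\simeq\psi_-\otimes\psi_+^\varrho\otimes\psi_+\simeq\psi_+.$$

By the first paragraph, an invertible interface therefore exists. Lemma 4.1 shows that $\omega\otimes E$ is invertible for some $E$. Hence $\omega$ is invertible. ∎

**Remark 4.1.** The theorem has a consequence for finite samples. Let $\psi$ be periodic, invertible and non-trivial. Consider symmetric Hamiltonians with uniformly almost local terms on squares $\Gamma_n$ of growing size. Suppose that they have ground states $\varphi_n$ with

$$|\varphi_n(a)-\psi(a)|\le|X|\,\|a\|\,f(\mathrm{dist}(X,\Gamma_n^c)),\qquad a\in\mathscr A_X.$$

Then the difference between the two lowest eigenvalues, counted with multiplicity, tends to zero.

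Indeed, suppose it stays bounded below along a subsequence. Translate each square by periods so that the midpoint of its right side stays near the origin. Extend the state by the vacuum and the Hamiltonian by the terms $n_p$. Along a further subsequence, the states and the terms converge. The inequality (5) passes to the limit, which is a gapped edge of $\psi$. This contradicts Theorem 1.

## 5 Concluding remarks

We have shown that the absence of a gapped edge characterizes the non-trivial periodic invertible states in two dimensions. Consequently, any invariant of invertible phases obstructs gapped interfaces between periodic states, whether or not it is locally computable. Conversely, a single gapped edge proves that the bulk is trivial.

The result has three limitations. First, the bulk must be periodic, although the interface may be arbitrarily disordered. We used periodicity to reproduce an edge at other positions with uniform bounds. Second, we have not treated continuous or anti-unitary symmetries. Third, we exclude a simple isolated ground state at the edge, but we do not determine the edge spectrum.

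The restriction to two dimensions is expected to be essential. In three dimensions, the surface of a non-trivial invertible state can be gapped by topological order.

## Appendix A. A criterion for triviality

We prove Lemma 2.3. Group the sites into $R\times R$ blocks, labeled by $j$. Let $N_j$ be one minus the vacuum projection of block $j$, and put $\delta_j=\varphi(N_j)^{1/2}\le\sqrt\varepsilon$. Locality now refers to the lattice of blocks. None of the constants below depends on $R$ or on the dimension of a block.

*A parent Hamiltonian.* Put $f_k=f(20^k)$ for $k\ge0$, and $f_{-1}=1$. If $\delta_j=0$, set $a_j=N_j$. Otherwise, let $k_0\ge0$ be the least integer with $f_{k_0}\le\delta_j$. Let $Q_k$ satisfy (6) at radius $20^kR$ about a site of the block. Define

$$b_{k_0}=N_j,\qquad b_{k+1}=b_k(1-Q_k).$$

Then $b_k$ is a contraction supported within distance $20^kR$ of that site. By (6),

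$$\|b_{k+1}\Omega\|\le f_k,\qquad\|b_{k+1}-b_k\|\le\|b_k\Omega\|+f_k\le2\min(\delta_j,f_{k-1}).$$

So $a_j=\lim b_k$ exists. It satisfies $a_j\Omega=0$ and $\|a_j-N_j\|\le C\sqrt{\delta_j}$. The family $(a_j)$ is $g$-local, with $g$ determined by $f$.

Let $v_j$ be the $G$-average of $a_j^*a_j-N_j$. Then $N_j+v_j\ge0$ and $\varphi(N_j+v_j)=0$. Thus $\varphi$ is a ground state of the interaction $N_j+v_j$, and $\|v_j\|\le C\sqrt{\delta_j}$.

*A normal form.* We follow the stability arguments of [17]. For a finite set of blocks $\Gamma$ and $s\in[0,1]$, put $h_j=N_j+s\,1_\Gamma(j)\,v_j$. Let $H_s=\sum_jh_j$ act in the vacuum representation, with dynamics $\tau^s$. Take $\nu$ as in Section 2.2 with $\Delta=1/2$, and define

$$K_s=\sum_{j\in\Gamma}\int dt\,\nu(t)\int_0^tdt'\,\tau^s_{t'}(v_j),\qquad\partial_sU_s=iK_sU_s,\qquad U_0=1.$$

As long as the ground state of $H_s$ stays simple with gap at least $1/2$, it equals $U_s|0\rangle$ [18]. In that case

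$$U_s^*\int\nu(t)\,\tau^s_t(h_j)\,dt\;U_s=N_j+c_j+q_j,\qquad q_j|0\rangle=0,$$

for some scalars $c_j$.

The $q_j$ are uniformly almost local. By (3), $\tau^s_t(N_j)$ and $U_s^*N_jU_s$ tend to $N_j$ as $\varepsilon\to0$. Hence $\sup_j\|q_j\|\to0$, uniformly in $\Gamma$ and $s$.

Write $q_j=\sum_{r\ge0}q_{j,r}$, where $q_{j,r}=(\mathbb E_{B_r(j)}-\mathbb E_{B_{r-1}(j)})q_j$ and $B_{-1}(j)=\emptyset$. Each $q_{j,r}$ is self-adjoint and annihilates the vacuum. Therefore

$$\pm q_{j,r}\le\|q_{j,r}\|\sum_{i\in B_r(j)}N_i.\tag{12}$$

By dominated convergence, we can choose $\varepsilon$ so that

$$\sum_r(2r+1)^4\sup_j\|q_{j,r}\|\le\tfrac14.\tag{13}$$

Filtering the terms does not change the dynamics. So $U_s^*H_sU_s$ equals $\sum_j(N_j+q_j)$ up to a constant. By (12) and (13), this sum is at least $\frac34\sum_jN_j$.

We have shown that a gap of at least $1/2$ on $[0,s]$ implies a gap of at least $3/4$. By continuity, the gap stays open up to $s=1$.

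Now let $\Gamma$ exhaust the lattice. By (3), the automorphisms $a\mapsto U_1^*aU_1$ converge to an LGA $\beta$, and each $q_j$ converges in norm. The bounds (12) and (13) persist. The terms of the generator of $\beta$ have norms $O(\|v_j\|)$. So $\beta$ is localized on the line if $\varphi(n_p)=O(|x|^{-\infty})$.

*Uniqueness.* The state $\varphi'=\varphi\beta^{-1}$ is a ground state of the interaction $N_j+q_j$. Put $\mu=\sup_j\varphi'(N_j)$.

Apply the ground state inequality to the operators $|0\rangle\langle e|$ on block $i$, and sum over a homogeneous orthonormal basis $e$. This says that resetting block $i$ to the vacuum cannot lower the energy.

The reset lowers the term $N_i$ by $\varphi'(N_i)$. If $i\in B_r(j)$, it replaces $q_{j,r}$ by its partial vacuum expectation on block $i$, which also obeys (12). All other terms are unchanged. By (13), $\varphi'(N_i)\le\mu/2$ for every $i$. Hence $\mu=0$, and $\varphi=\mathbf 0\beta$. ∎

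## Appendix B. Factorization of the GNS space

We prove (8). Let $\varphi$ be a line defect. Choose $r$ so large that the distance in Lemma 3.3 is less than $2$. Let $\mathcal M_\pm$ be the von Neumann algebras generated by the regions $\Lambda_\pm$. An even central element of either algebra commutes with all observables, so it is a scalar. In particular, $\mathcal M_\pm$ is isomorphic to the GNS algebra of $\varphi_{\Lambda_\pm}$.

The state $\varphi_{B^c}$ is a finite mixture of pure states, and it is not disjoint from $\varphi_{\Lambda_+}\otimes\varphi_{\Lambda_-}$. So the spatial graded tensor product of $\mathcal M_+$ and $\mathcal M_-$ has a non-zero atomic summand.

The two gradings generate a finite group that preserves the atomic part. Its fixed-point algebra is $\mathcal M_+^{\rm even}\,\bar\otimes\,\mathcal M_-^{\rm even}$. Fixed points of a finite group in an atomic algebra form an atomic algebra. It follows that $\mathcal M_+^{\rm even}$ has a minimal projection $e$.

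A graded $C^*$-algebra whose even part is $\mathbb C$ has dimension at most two. Applied to $e\mathcal M_+e$, this shows that $\mathcal M_+$ has a minimal projection. The central projection onto the atomic part is even, so $\mathcal M_+$ is atomic. The same observation shows that its center has dimension at most two.

Adding the finitely many sites of $B$ with $y>0$ does not affect these conclusions. Hence the algebra $\mathcal M$ of the upper half-plane is either $B(\mathcal K)$ or $B(\mathcal K)\otimes\mathrm{Cl}_1$, the two cases familiar from fermion chains [19].

Horizontal translation does not change $\mathcal M$ or its $G$-action. So the upper half-plane algebra of $\Phi$ is the graded tensor power $\mathcal M^{\otimes m}$. We pass to it in three steps.

1. The square $\mathcal M^{\otimes2}$ is a type I factor. Its grading is implemented by a self-adjoint unitary $\Theta$, which $G$ preserves up to sign.
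2. The grading of $\mathcal M^{\otimes4}$ is implemented by $\Theta\otimes\Theta$, which $G$ fixes. So $G$ is implemented on this factor by a projective representation consisting of even operators.
3. The group $H^2(G,U(1))$ is annihilated by $|G|$. So the $|G|$-th tensor power of this representation can be rescaled to a linear one.

Thus $\mathcal M^{\otimes m}=B(\mathcal H_{>0})$, with $G$ acting through a linear representation. Let $\mathcal H_{\le0}$ be the multiplicity space. The representation of $G$ that fixes $\Omega$ normalizes $B(\mathcal H_{>0})$, so it is the tensor product of this representation with a linear representation on $\mathcal H_{\le0}$. We grade both factors by $z$. This proves (8). ∎
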